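\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ep}{\epsilon}
\newcommand{\gap}{\boldsymbol\delta}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Random matrix statistics for the eigenvalues of Schr\"odinger operators on flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
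We show that a bounded potential can destroy the integrable structure of the high energy spectrum of a flat torus. On every flat torus of dimension $d\ge5$, for a generic potential of class $C^s$ with $s<d/2-2$ and almost every Floquet parameter, the level spacings follow the GUE law and the eigenfunctions are quantum ergodic along a sequence of energy cutoffs. On the cubic three-dimensional torus, for a fractional Brownian potential of Hurst index below $1/2$, the ratios of consecutive spacings almost surely follow the GOE law, along the whole spectrum. Both results come from a universality theorem for Gaussian matrices with dependent entries.
\end{abstract}

\tableofcontents

\section{Introduction}

The high energy spectrum of $-\Delta+V$ on a flat torus $\R^d/\Gamma$ is usually studied by perturbation theory. Feldman, Kn\"orrer and Trubowitz \cite{FKT} and Friedlander \cite{Fr} proved that most eigenvalues of the Laplacian are stable, and the theory was developed in \cite{Ka,Ve,PS}. For smooth $V$, Bambusi, Langella and Montalto \cite{BLM} attached to every eigenvalue a point of the dual lattice and an asymptotic expansion. For a typical Floquet parameter most eigenfunctions are then close to plane waves, so the operator inherits the integrability of the geodesic flow. One expects Poisson statistics for its eigenvalues \cite{BT}; for $V=0$ see \cite{EMM,Ma}. Random matrix statistics \cite{BGS} and equidistribution of eigenfunctions in phase space \cite{Sh} are instead associated with chaotic flows.

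The results valid in arbitrary dimension need $V$ to be smooth, or to have a number of derivatives which grows with $d$. A bounded potential does not change the classical high energy limit, so one may ask whether this requirement is only technical. We prove that it is not. \emph{On every flat torus of dimension $d\ge 2k+5$ there are arbitrarily small $C^k$ potentials for which, along a sequence of energy cutoffs, the level spacings are those of the GUE and almost all eigenfunctions equidistribute in phase space.} Such potentials are in fact generic (Theorem \ref{main1}). On the cubic three-dimensional torus we obtain random matrix statistics along the whole spectrum, almost surely, for a natural class of H\"older continuous Gaussian potentials (Theorem \ref{main2}).

The exponent $d/2-2$ has a simple origin. At energy $R^2$ the mean spacing is $R^{2-d}$. The Fourier coefficients of a $C^s$ function at frequencies of size $R$ can all be almost as large as $R^{-s-d/2}$, and they couple plane waves with unrelated directions. The coupling exceeds the spacing when $s<d/2-2$. A short energy window then resembles the Rosenzweig--Porter model \cite{RP}. Resonance counting of this kind is familiar in physics; Altshuler and Levitov \cite{AL} applied it to Bloch waves scattered by singular potentials.

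We mention the closest rigorous results. GOE statistics are known for sequences of discrete random Schr\"odinger operators of growing volume \cite{VV,And}. For random semiclassical perturbations of Anosov systems, Moy \cite{Moy} studies GOE and GUE fluctuations of smoothed counting functions. Point scatterers on arithmetic tori can be quantum ergodic \cite{KU}, but their spacing laws are of a different type \cite{Lu}. Here the manifold and the continuous potential are fixed, the energy tends to infinity, and individual spacings are resolved.

\vskip5pt

A potential is far from a Wigner matrix: its matrix $\hat V(\xi-\eta)$ has dependent entries and no randomness on the diagonal. Moreover the low frequencies of $V$ are much larger than those responsible for level repulsion. We put the low frequencies in the unperturbed operator, and prove a universality theorem for $D+X$ which requires little information on $D$ and only two estimates on the covariance of $X$.

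The matrix $X$ is switched on in two steps. The first is analyzed by the method of random characteristics, which we take from von Soosten and Warzel \cite{SW}. It delocalizes the eigenvectors. In the second step $X$ is compressed to a few of these eigenvectors, where it is close in total variation to a GOE or GUE matrix. The theorem of Landon, Sosoe and Yau \cite{LSY} then applies.

In dimension $d\ge5$ we reach this setting through the structure theorem of \cite{BLM}, together with the fact that a typical thin energy shell contains no parallelograms. On the cubic torus we count rectangles with vertices on a sphere.

\vskip10pt

Part I contains the statements: Section \ref{results} for Schr\"odinger operators and Section \ref{matrices} for matrices. Part II contains the proofs. Sections \ref{loclaw} and \ref{window} prove the matrix theorem, and Sections \ref{high} and \ref{cubic} apply it to tori. Two appendices deal with lattice points and with the passage from point processes to spacings.

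\vskip25pt
\noindent{\Large\bf PART I: Statements}

\section{The spectral theorems}\label{results}

\subsection{Preliminaries}

Let $\Gamma\subset\R^d$ be a lattice, $\Gamma^*$ its $2\pi$-dual, and give $\T^d_\Gamma=\R^d/\Gamma$ the normalized measure. Let $H=-\Delta+V$, with $V$ real, act on functions satisfying $u(x+\gamma)=e^{i\kappa\cdot\gamma}u(x)$ for $\gamma\in\Gamma$. The plane waves $e_p=e^{ip\cdot x}$, $p\in\Gamma^*+\kappa$, form an orthonormal basis. The Weyl density is
$$
\nu(E)=c_0\int_{\R^d}\delta(|p|^2-E)\,dp=c_\Gamma E_+^{d/2-1},\qquad c_0^{-1}={\rm vol}(\R^d/\Gamma^*).
$$
Given eigenvalues $\lambda_1\le\lambda_2\le\dots$ and $k\ge1$, put
$$
\gap_j=(\lambda_{j+1}-\lambda_j,\dots,\lambda_{j+k}-\lambda_{j+k-1}).
$$
We write ${\rm Sine}_\beta$ for the bulk limit of the GOE ($\beta=1$) or GUE ($\beta=2$), with intensity one. We write ${\sf P}_\beta$ for the law of the $k$ spacings which follow a typical point, that is, their law under the Palm measure.

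For $a\in C^\infty(\T^d_\Gamma\times S^{d-1})$ and $\kappa\notin\Gamma^*$ set ${\rm Op}(a)e_p=a(x,p/|p|)e_p$, and let $\bar a$ be the average of $a$. Let $c^s$ be the closure of the real smooth functions in $C^s(\T^d_\Gamma)$. Finally $g_m$, $m\in\Gamma^*\setminus\{0\}$, are standard complex Gaussian variables, independent except for $g_{-m}=\overline{g_m}$, and $g_0=0$.

\subsection{Main results}

\begin{theorem}\label{main1}
Let $d\ge5$, let $\Gamma$ be any lattice and let $0\le s<d/2-2$. For every $V$ in a dense $G_\delta$ subset of $c^s$ there is a sequence $J_i\to\infty$ such that the following holds for almost every $\kappa$.
\begin{itemize}
\item[(i)] For every $k$ and every bounded continuous $f$ on $\R^k$,
$$
\frac1{J_i}\sum_{j\le J_i}f\big(\nu(\lambda_j)\gap_j\big)\longrightarrow\int f\,d{\sf P}_2 .
$$
\item[(ii)] For every orthonormal basis with $Hu_j=\lambda_ju_j$ and every symbol $a$,
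$$
\frac1{J_i}\sum_{j\le J_i}\big|\langle u_j,{\rm Op}(a)u_j\rangle-\bar a\big|^2\longrightarrow0 .
$$
\end{itemize}
\end{theorem}

\begin{remark}
By (ii), all but $o(J_i)$ of the first $J_i$ eigenfunctions have overlap $o(1)$ with every plane wave. Hence no fixed number of derivatives makes plane waves stable in all dimensions.
\end{remark}

\begin{theorem}\label{main2}
On $\R^3/(2\pi\Z)^3$, with $\kappa=0$, let
$$
V=\sum_{m\ne0}\sigma_mg_me_m,\qquad C^{-1}|m|^{-\alpha}\le\sigma_m=\sigma_{-m}\le C|m|^{-\alpha},\qquad \tfrac32<\alpha<2 .
$$
Let $f$ be bounded on $[0,\infty)^k$, continuous on $(0,\infty)^k$ and homogeneous of degree zero. Then, almost surely,
$$
\lim_{J\to\infty}\frac1J\sum_{j\le J}f(\gap_j)=\int f\,d{\sf P}_1 .
$$
\end{theorem}

\begin{remark}
This $V$ is almost surely H\"older continuous of every order below $\alpha-3/2$, and it need not be small. We use ratios of spacings because the spectrum clusters near the integers, so that $\nu$ is not its local density.
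\end{remark}

\begin{remark}
We do not prove that the exponents $d/2-2$ and $\alpha=2$ are optimal. Nor do we know whether some $V$ satisfies Theorem \ref{main1} with $J_i=i$.
\end{remark}

\section{The universality theorem}\label{matrices}

All objects depend on a large parameter $N$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(N^{-A})$ for every $A$. We write $a\prec b$, or $a=O_\prec(b)$, if $|a|\le N^\ep b$ w.o.p.\ for every $\ep>0$; this also applies to deterministic quantities. Similarly, ``$a=o(b)$ w.o.p.'' means that $|a|\le\ep b$ w.o.p.\ for every $\ep>0$. The large parameters used together below are bounded by powers of each other, so any of them may play the role of $N$. Since we work with arbitrary sequences, conclusions are uniform whenever the hypotheses are.

We use Gaussian concentration, the Gaussian Poincar\'e inequality, and the bound $F\prec(\E|F|^2)^{1/2}$ for polynomials of degree at most two in Gaussian variables. We also use the following consequence of \cite[Theorem 4.1]{Tr}: a centered Gaussian Hermitian matrix $Y$ of size $N^{O(1)}$ satisfies
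\begin{equation}\label{NCK}
\|Y\|\prec\|\E Y^2\|^{1/2}.
\end{equation}
For operators, $\|\cdot\|_1$ and $\|\cdot\|_2$ are the trace and Hilbert--Schmidt norms. GOE and GUE matrices are normalized to have off-diagonal variance one.

\begin{definition}\label{adm}
Fix $0<c<1/4$. A centered Gaussian $N\times N$ matrix $X$, real symmetric ($\beta=1$) or Hermitian ($\beta=2$), is \emph{admissible} if it has the following two properties.
\begin{itemize}
\item[(A1)] For all complex matrices $A,B$,
$$
|\E\Tr(AX)\Tr(BX)|+|\E\Tr(AXBX)-\Tr A\Tr B|\prec\|A\|_2\|B\|_2 .
$$
\item[(A2)] There are at most $N^2$ vectors $f_l\in\C^N$ of norm at most one, and a matrix $\Lambda\ge0$ with $\Tr\Lambda\prec N$, with the following property. If unit vectors $u_1,\dots,u_4$ (real if $\beta=1$) satisfy
\begin{equation}\label{deloc}
\max_l|\langle f_l,u_i\rangle|^2\le N^{-c},\qquad\langle u_i,\Lambda u_i\rangle\le N^{c/2},
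\end{equation}
then $\E\langle u_1,Xu_2\rangle\langle u_3,Xu_4\rangle$ differs from its GOE, respectively GUE, value by $O_\prec(N^{-c/16})$.
\end{itemize}
\end{definition}

Let $D$ be a deterministic matrix with the same symmetry, and $\fm(\zeta)=\Tr(D-\zeta)^{-1}$. By \cite{Bi}, the map $\zeta\mapsto\zeta-\fm(\zeta)$ sends $\{\zeta\in\C_+:\Tr|D-\zeta|^{-2}<1\}$ conformally onto $\C_+$, and extends to a homeomorphism of the closures. Let $\omega$ be its inverse. For $E\in\R$ put
$$
v=\im\omega(E),\qquad\varrho(E)=v/\pi,\qquad M=(D-\omega(E))^{-1}.
$$
The Stieltjes transform of $\varrho\,dE$ is $\fm\circ\omega$. Thus $\varrho$ is the density of the free convolution with the semicircle law, normalized to have mass $N$. If $v>0$, then $\Tr MM^*=1$, and so $v\le\sqrt N$.

\begin{definition}
The energy $E$ is \emph{regular} if
\begin{equation}\label{reg}
v\ge N^c,\qquad\Tr|M|\prec v,\qquad\Tr(\Lambda MM^*)\prec1 .
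\end{equation}
\end{definition}

\begin{theorem}\label{univ}
Let $X$ be admissible.
\begin{itemize}
\item[(i)] If $E$ is regular, the spectrum of $\varrho(E)(D+X-E)$ converges in law to ${\rm Sine}_\beta$.
\item[(ii)] Suppose that all but $o(N)$ eigenvalues of $D$ lie in an interval of length $N^{1-2c}$. Then there are random numbers $0<\varrho_j\le\sqrt N$ such that, for every bounded continuous $f$, the spacings of $D+X$ satisfy
$$
\frac1N\sum_{j\le N-k}f(\varrho_j\gap_j)=\int f\,d{\sf P}_\beta+o(1)\qquad\text{w.o.p.}
$$
\end{itemize}
\end{theorem}

\vskip25pt
\noindent{\Large\bf PART II: Proofs}

\section{The local law}\label{loclaw}

Let $X_r$, $0\le r\le1$, be a matrix Brownian motion with $X_1=X$. Write $\cS[B]=\E XBX$. By (A1),
\begin{equation}\label{S}
\cS[B]=\Tr B+\cS'[B],\qquad\|\cS'[B]\|_2\prec\|B\|_2 .
\end{equation}

\begin{lemma}\label{flow}
Let $\zeta\in\C_+$ and put
$$
y=\im\fm(\zeta),\quad z_r=\zeta-r\fm(\zeta),\quad\eta_r=\im z_r,\quad G_r=(D+X_r-z_r)^{-1}.
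$$
Suppose $T\le1$ and $y\eta_T\ge N^\ep$ for a fixed $\ep>0$. Then, for every deterministic $B\ge0$,
$$
\im\Tr BG_T=(1+o(1))\im\Tr BG_0\qquad\text{w.o.p.}
$$
\end{lemma}

\begin{proof}
Put $\Delta_r=\Tr G_r-\fm(\zeta)$, so that $\Delta_0=0$. It\^o's formula gives
\begin{equation}\label{ito}
dG=-G\,dX\,G+\Delta\,G^2\,dr+G\,\cS'[G]\,G\,dr .
\end{equation}
Note that $d\eta_r=-y\,dr$. Also $\eta_0/\eta_T\le N$, because $y\eta_0\le N$.

Stop the process when $|\Delta_r|$ reaches $N^{\ep/4}/\eta_r$. Until then
$$
\|G_r\|_2^2=\im\Tr G_r/\eta_r\le y/\eta_r+N^{\ep/4}/\eta_r^2=:b_r\le2y/\eta_r .
$$
Take the trace of \eqref{ito}. By (A1), the martingale has quadratic variation $\prec\int_0^ry\eta^{-3}\le\eta_r^{-2}$. Hence it is $O_\prec(1/\eta_r)$, uniformly in $r$, as one sees by splitting the range of $\eta_r$ dyadically. The last term contributes $\prec\int_0^ry\eta^{-2}\le1/\eta_r$. Therefore
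$$
|\Delta_r|\le O_\prec(1/\eta_r)+\int_0^rb_q|\Delta_q|\,dq .
$$
Since $\exp\int_q^rb\le2\eta_q/\eta_r$, Gronwall's inequality gives $\Delta_r\prec1/\eta_r$. In particular, w.o.p.\ the process is not stopped before $T$.

Now let $B\ne0$ and $Y_r=\im\Tr BG_r$. We have
$$
\|GBG\|_1\le\|GB^{1/2}\|_2\|B^{1/2}G\|_2=Y/\eta .
$$
By \eqref{ito}, the quadratic variation of $\log Y$ is $\prec\int_0^T\eta^{-2}\le(y\eta_T)^{-1}$. Its total drift is
$$
\prec\int_0^T\big(\eta^{-2}+y^{1/2}\eta^{-3/2}\big)\,dr\le3(y\eta_T)^{-1/2}.
$$
So $\log(Y_T/Y_0)\prec N^{-\ep/2}$.
\end{proof}

\begin{corollary}\label{local}
Let $E$ be regular, $1-N^{-c}\le T\le1$, $0<\ep<c/2$, and let $B\ge0$ be deterministic.
\begin{itemize}
\item[(a)] W.o.p., for all $z$ with $|z-E|\le vN^{-\ep}$ and $\im z\ge N^\ep/v$,
$$
\im\Tr B(D+X_T-z)^{-1}=(1+o(1))\,v\Tr(BMM^*).
$$
\item[(b)] W.o.p., every interval $J$ of length at least $N^{2\ep}/v$, contained in the $vN^{-2\ep}$-neighborhood of $E$, contains $(1+o(1))\varrho(E)|J|$ eigenvalues of $D+X_T$.
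\item[(c)] $\Tr\,(1+v|D+X_T-E|)^{-1}\prec1$.
\item[(d)] $\varrho(E')=(1+o(1))\varrho(E)$ for $|E'-E|\le vN^{-\ep}$.
\end{itemize}
\end{corollary}

\begin{proof}
Write $\omega=\omega(E)$ and $\varphi(\zeta)=\zeta-T\fm(\zeta)$. Then $\varphi(\omega)-E=(1-T)\Tr M\prec vN^{-c}$. H\"older's inequality gives $1=(\Tr|M|^2)^3\le(\Tr|M|)^2\Tr|M|^4$. Hence
$$
\re\varphi'(\omega)\ge T(1-\re\Tr M^2)=2Tv^2\Tr|M|^4\ge N^{-\ep/4}.
$$
Moreover $|\varphi''(\zeta)|\le16/v$ for $|\zeta-\omega|\le v/2$. By Rouch\'e's theorem, each $z$ with $|z-E|\le2vN^{-\ep}$ equals $\varphi(\zeta)$ for some $\zeta$ with $|\zeta-\omega|\le vN^{-\ep/2}$. For this $\zeta$,
$$
\im(D-\zeta)^{-1}=(1+o(1))\,vMM^* .
$$
Lemma \ref{flow} gives (a) for each $z$. A net and Harnack's inequality give it for all $z$ at once. For $T=1$ and $\im z>0$ we have $\zeta=\omega(z)$, which proves (d).

For (b), rescale $J$ to the unit interval. By (a) with $B=1$, the Poisson transforms of the normalized counting measures tend to $1$ on $\C_+$. So these measures tend vaguely to Lebesgue measure.

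For (c) it suffices to show that, for $y\ge1/v$, there are $O_\prec(vy)$ eigenvalues within distance $y$ of $E$. This follows from (a) if $y\le vN^{-\ep}$, and is trivial if $y\ge N$. If $vN^\ep\le y\le N$, take $\zeta=\omega+iy$. Then $|\fm(\zeta)|\le\Tr|M|\prec v$ and $\varphi(\zeta)=E+iy+O_\prec(v)$. Also $\im\zeta\,\im\fm(\zeta)\ge v^2$, since this product increases with $y$. So Lemma \ref{flow} applies and gives the bound. The remaining $y$ follow by monotonicity, as $\ep$ is arbitrary.
\end{proof}

\section{Reduction to an energy window}\label{window}

\subsection{The reduction lemma}

The next lemma is used twice, once in infinite dimension. Let $n\to\infty$ and $t=n^{1/100}$. Let $D$ be self-adjoint, with an orthonormal eigenbasis $Du_a=x_au_a$ and $\#\{a:|x_a|\le y\}\le(ny)^C$ for $y\ge1$. Let $X$ be a finite sum of bounded self-adjoint operators with independent standard real Gaussian coefficients, with $\|X\|\prec n^C$. As before, $\cS[B]=\E XBX$.

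Let $I=\{a:|x_a|\le n\}$, assumed nonempty. Let $P$ be the corresponding projector, $Q=1-P$ and $G=D^{-1}Q$. The subscript $I$ denotes compression to the range of $P$.

\begin{lemma}\label{schur}
Assume that, for some real $\varsigma$ and all $a,b\in I$,
\begin{gather}
\sum_{a'\in I}\frac1{1+|x_{a'}|}+\big\|\cS[|G|]\big\|+\big\|\cS[u_au_a^*]\big\|\prec1,\label{W1}\\
\langle u_a,\cS[G]u_b\rangle=\varsigma\delta_{ab}+O_\prec(n^{-1/2}).\label{W2}
\end{gather}
Put $K=D+\sqrt tX$ and $K'=D_I+\sqrt tX_I-t\varsigma$. Then $\varsigma\prec1$ and, for $\psi\in C_c^\infty(\R)$ and $1\le\eta\le t$,
$$
\|\psi(K/\eta)-\psi(K'/\eta)\oplus0\|_1\prec n^{-1/4}.
$$
\end{lemma}

\begin{proof}
The bound on $\varsigma$ holds because $\cS$ preserves positivity. Let $L=|D|+t^3$. By \eqref{W1}, $\|\cS[L^{-1}]\|\prec1$. Apply \eqref{NCK} after discarding the subspace $|D|>n^{C'}$, whose contribution is negligible for large $C'$. We obtain
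$$
\|L^{-1/2}XL^{-1/2}\|\prec t^{-3/2},\qquad\big\||G|^{1/2}X|G|^{1/2}\big\|\prec n^{-1/2}.
$$
Let $z=i\eta$ and $z_0=it^3$. Let $A,A_0$ be the resolvents of $K$ at $z,z_0$, and let $A'$ be that of $K'$ at $z$. A Neumann series gives $\|L^{1/2}A_0L^{1/2}\|\prec1$. The identity
$$
A=A_0+(z-z_0)A_0^2+(z-z_0)^2A_0AA_0,
$$
and the same argument for $K'$, give
\begin{equation}\label{weighted}
\|L^{1/2}A\|+\|AL^{1/2}\|+\|L^{1/2}A'\|\prec t^{3/2}.
\end{equation}
In particular $\|QA\|+\|AQ\|\prec t^{3/2}n^{-1/2}$.

By Schur's formula, $A_I=(D_I+\sqrt tX_I-z-\Sigma)^{-1}$, where
$$
\Sigma_{ab}=t\langle y_a,({\rm sgn}\,D+Y)^{-1}y_b\rangle,\qquad y_a=|G|^{1/2}Xu_a,
$$
and $Y=|G|^{1/2}(\sqrt tX-z)|G|^{1/2}$ acts on the range of $Q$. We have $\|y_a\|\prec1$ and $\|Y\|\prec(t/n)^{1/2}$. Hence
$$
\Sigma_{ab}=t\langle Xu_a,GXu_b\rangle+O_\prec(t^{3/2}n^{-1/2}).
$$
The mean of $\langle Xu_a,GXu_b\rangle$ is given by \eqref{W2}. By the Poincar\'e inequality and \eqref{W1}, its variance is $\prec\E\|GXu_a\|^2+\E\|GXu_b\|^2\prec1/n$. So all entries of $\Sigma-t\varsigma$ are $O_\prec(t^{3/2}n^{-1/2})$. Since $\Tr L_I^{-1}\prec1$, the same bound holds for $\|L_I^{-1/2}(\Sigma-t\varsigma)L_I^{-1/2}\|_2$. The resolvent identity and \eqref{weighted} now give
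\begin{equation}\label{resdiff}
\|A-A'\oplus0\|\prec t^{9/2}n^{-1/2}.
\end{equation}

Finally, $\psi(K/\eta)$ is a fixed smooth function of the unitary operator $1+2i\eta A$, and this function vanishes near $1$. Expanding it in a Fourier series shows that the difference in the statement has operator norm $\prec t^{11/2}n^{-1/2}$. The rank of $\psi(K'/\eta)$ is at most $C\eta^2\|A'\|_2^2\prec t^5$. By \eqref{resdiff} and Weyl's inequality for singular values, the same bound holds for $K$. The claim follows, as $t^{11}\le n^{1/4}$.
\end{proof}

\subsection{Proof of Theorem \ref{univ}}

We use the following case of \cite[Theorem 2.2 and the remark after it]{LSY}.

\begin{theorem}[Landon, Sosoe, Yau]\label{LSY}
Fix $a_1,a_2\in(0,1)$ and $\ep>0$. Let $A$ be a deterministic real diagonal matrix of size $n$, with $\|A\|\le n^C$ and
$$
C^{-1}\le n^{-1}\im\Tr(A-x-iy)^{-1}\le C\quad\text{for }|x|\le n^{-a_1},\ n^{-a_2}\le y\le10 .
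$$
Let $Z$ be a GOE or GUE matrix, $n^{\ep-a_2}\le\tau\le n^{-\ep-2a_1}$ and $|x|\le n^{-a_1}/2$. Then the correlation functions of $A+\sqrt{\tau/n}\,Z$ at $x$, rescaled by the density of the free convolution, converge vaguely to those of ${\rm Sine}_\beta$.
\end{theorem}

The sine processes are determined by their correlation functions, so this gives convergence in law. For $0\le\phi\in C_c^\infty(\R)$ write
$$
\Phi(A)=\exp(-\Tr\phi(A)),
$$
and let $\Phi_\beta$ be the expectation of the corresponding functional of ${\rm Sine}_\beta$. Convergence in law is equivalent to $\E\Phi\to\Phi_\beta$ for all $\phi$ in a suitable countable family.

\begin{proof}[Proof of (i)]
Put $\varrho=\varrho(E)$, $n=N^{c/100}$, $t=n^{1/100}$ and $T=1-t/\varrho^2\ge1-N^{-c}$. Then
$$
\varrho(D+X_1-E)=D'+\sqrt tX',\qquad D'=\varrho(D+X_T-E),
$$
where $X'$ is a copy of $X$ independent of the past up to time $T$. Condition on this past, and assume the conclusions of Corollary \ref{local}, which hold w.o.p.

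We apply Lemma \ref{schur} to $D'$ and $X'$. By Corollary \ref{local}(c), $\sum_a(1+|x_a|)^{-1}\prec1$. Hence $\Tr|G|\prec1$ and $\|G\|_2^2\prec1/n$. By \eqref{S}, conditions \eqref{W1} and \eqref{W2} hold with $\varsigma=\Tr G$. So we may replace $D'+\sqrt tX'$ by $D'_I+\sqrt tX'_I-t\varsigma$.

Corollary \ref{local}(a) gives $\langle u_a,Bu_a\rangle\prec\Tr(BMM^*)$ for $a\in I$. Take $B=f_lf_l^*$ and $B=\Lambda$, and use $\|M\|^2\le N^{-2c}$. This shows that the $u_a$, $a\in I$, satisfy \eqref{deloc}; for $\beta=1$ we choose them real. The matrix $X'_I$ has $O(n^2)$ real coordinates. By (A2), their covariance matrix differs from that of a GOE or GUE matrix $Z$ by $O_\prec(n^2N^{-c/16})=o(1)$ in Hilbert--Schmidt norm. Therefore the laws of $X'_I$ and $Z$ are at total variation distance $o(1)$.

By Corollary \ref{local}(b), every interval $J\subset[-n,n]$ with $|J|\ge n^\ep$ contains $(1+o(1))|J|$ of the $x_a$. So Theorem \ref{LSY} applies to $D'_I/n$, with $a_1=1/10$, $a_2=199/200$, $\tau\sim2t/n$ and $x=t\varsigma/n$.

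It remains to identify the density. The subordination point $\omega'$ of $D'_I+\sqrt tZ$ at $t\varsigma$ lies on the boundary of $\{t\sum_I|x_a-\omega'|^{-2}<1\}$. By Cauchy--Schwarz, $|\omega'-t\varsigma|\le(t|I|)^{1/2}=o(n)$. The equidistribution of the $x_a$ then forces $\im\omega'=(1+o(1))\pi t$, so the density is $1+o(1)$. We have proved
\begin{equation}\label{cond}
\E\big[\Phi(\varrho(D+X_1-E))\,\big|\,X_T\big]=\Phi_\beta+o(1)\qquad\text{w.o.p.},
\end{equation}
which implies (i).
\end{proof}

\begin{proof}[Proof of (ii)]
Let $a$ be an eigenvalue of $D$. Since $\omega(z)=z-N/z+O(z^{-2})$, the function $(a-\omega(z))^{-1}$ is the Stieltjes transform of a probability measure $\mu_a$ with mean $a$ and variance $N$. These measures add up to $\varrho\,dE$, and $\mu_a$ has density $\varrho|a-\omega|^{-2}$.

By Chebyshev's inequality, all but $o(N)$ of the mass of $\varrho$ lies in an interval of length $3N^{1-2c}$. Hence $\int_{v<N^c}\varrho=o(N)$. Next,
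$$
\int\Tr(\Lambda MM^*)\varrho\,dE=\Tr\Lambda .
$$
The set $\{v\ge1\}$ has measure at most $\pi N$, and $|a-\omega|^{-1}\le1$ on it. The weak $L^1$ bound for Stieltjes transforms gives $\int_{v\ge1}|a-\omega|^{-1}dE\le C\log N$. Summing over $a$,
$$
\int_{v\ge1}v^{-1}\Tr|M|\,\varrho\,dE\le CN\log N .
$$
By Markov's inequality there is a deterministic set $\cR$, on which \eqref{reg} holds uniformly, with $\int_\cR\varrho=(1-o(1))N$.

Consider
$$
Y=\frac1N\int_\cR\Phi\big(\varrho(E)(D+X_1-E)\big)\varrho(E)\,dE .
$$
By \eqref{cond}, Fubini's theorem and Markov's inequality, $\E[Y|X_{1-N^{-c}}]=\Phi_\beta+o(1)$ w.o.p. By Corollary \ref{local}(d) and $\varrho\le\sqrt N$, we have $|\partial Y/\partial\lambda_j|\le CN^{-1/2}$. By the Hoffman--Wielandt inequality, $Y$ is a $C$-Lipschitz function of $X_1$ for the norm $\|\cdot\|_2$. Gaussian concentration and (A1) give
$$
Y-\E[Y|X_{1-N^{-c}}]\prec N^{-c/2}.
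$$
So $Y=\Phi_\beta+o(1)$ w.o.p., and Lemma \ref{gaps} concludes the proof.
\end{proof}

\section{Tori of dimension at least five}\label{high}

Fix a real trigonometric polynomial $V_0$ of mean zero, and $0<\gamma<\min(10^{-4},d/2-2-s)$. For $R\to\infty$ let
\begin{equation}\label{Wdef}
W=\sum_{0<|m|\le10R}g_me_m,
\end{equation}
and put $\sigma=R^{2-d+\gamma}$, $H_0=-\Delta+V_0$, $H=H_0+\sigma W$. We have $\|W\|_\infty\prec R^{d/2}$. Bernstein's inequality gives
\begin{equation}\label{small}
\|\sigma W\|_{C^s}=o(1)\qquad\text{w.o.p.}
\end{equation}
Fix $\ep_0>0$. For $E\in[\ep_0R^2,R^2]$ set
$$
\theta=R^{2\gamma},\qquad t=(\sigma\nu(E))^2\asymp\theta,\qquad n=t^{100},\qquad w=n/\nu(E).
$$
Thus $n=O(R^{1/50})$ and $w\asymp nR^{2-d}$.

\subsection{Geometry of a typical energy shell}

We begin with the standard quasimodes. Let $M_0$ be a large constant. Suppose $|p\cdot m|\ge R^{1/2}/2$ for all $m\in\Gamma^*$ with $0<|m|\le M_0$. The compression of $H_0$ to the span of the $e_{p+m}$, $|m|\le M_0$, has a simple eigenvalue $|p|^2+O(R^{-1/2})$, with normalized eigenvector $\psi_p=e_p+O(R^{-1/2})$. The gradient of this eigenvalue in $p$ is
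$$
2\sum_m(p+m)|\hat\psi_p(p+m)|^2=2p+O(R^{-1}).
$$
Iterating the eigenvalue equation, $\hat\psi_p(p+m)=O(R^{-j/2})$ if $m$ is not a sum of fewer than $j$ frequencies of $V_0$.

Call $p$ \emph{nonresonant} if $|p\cdot m|\ge R^{1/2}$ for $0<|m|\le M_0$. Cutting off the correction to $|p|^2$, we obtain a smooth function $\mu$ on $\R^d$ with
\begin{equation}\label{mu}
\big|\mu(p)-|p|^2\big|+|\nabla\mu(p)-2p|\le CR^{-1/2}.
\end{equation}
If $M_0$ is large, $\|(H_0-\mu(p))\psi_p\|\le R^{-3d}$ for nonresonant $p$. Define
$$
x_p=\nu(E)(\mu(p)-E),\qquad S=S_E=\{p\in\Gamma^*+\kappa:|x_p|\le n\}.
$$
Put $\ell=\theta^{0.8}$. The \emph{blocks} are the sets $\{p:l\ell\le x_p<(l+1)\ell\}$ with $l\in\Z$, $|l|\le\theta^{0.3}$.

\begin{lemma}\label{good}
Fix a real $b\in C^\infty(S^{d-1})$ with $\bar b=0$. Choose $\kappa$ and $E\in[\ep_0R^2,R^2]$ uniformly at random. With probability $1-o(1)$ the following hold.
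\begin{itemize}
\item[(G1)] The eigenvalues of $H_0$ in $[E-w,E+w]$ are simple and equal to $\mu(p)+O(R^{-3d})$, $p\in S$. Their normalized eigenfunctions can be chosen with $\|u_p-e_p\|_\infty\le CR^{-1/2}$. The points $E\pm w$ are at distance at least $R^{-d}$ from the spectrum.
\item[(G2)] The differences $p-p'$, for $p\ne p'$ in $S$, are all distinct and have length at least $R^{1/2}$.
\item[(G3)] $\sum(1+\nu(E)|\lambda-E|)^{-1}\le\log^2R$, where $\lambda$ runs over the eigenvalues of $H_0$ below $4R^2$.
\item[(G4)] Each block has $\ell+o(\ell)$ points, and the sum of $b(p/|p|)$ over it is $o(\ell)$.
\end{itemize}
\end{lemma}

\begin{proof}
We use $\E_\kappa\sum_pF(p)=c_0\int F$. Integrating along $m$ and using \eqref{mu}, we have for $m\ne0$
\begin{equation}\label{slab}
\big|\{|p|\le3R:|\mu(p+m)-\mu(p)|\le y\}\big|\le CR^{d-1}y/|m| .
\end{equation}

(G1) Call $p$, $|p|\le2R$, \emph{bad} if it is resonant or if $|\mu(p)-\mu(p')|\le R^{1-d}$ for some $p'\ne p$ in $\Gamma^*+\kappa$. By \eqref{slab}, the expected number of bad points is $O(R^{d-1/2})$. To each other $p$ assign an eigenvalue within $R^{-3d}$ of $\mu(p)$. These eigenvalues are distinct.

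Since $V_0$ is bounded, $H_0$ has at most $\#\{|p|^2\le4R^2+C\}$ eigenvalues below $4R^2+1$. So the expected number of unassigned ones, with multiplicity, is also $O(R^{d-1/2})$. Except with probability $O(nR^{-1/2})$, no unassigned eigenvalue and no $\mu(p)$ with $p$ bad lies within $2w$ of $E$. The condition on $E\pm w$ fails with probability $O(R^{-2})$.

Outside these events, each eigenvalue in the window is $R^{1-d}/2$-separated from the rest of the spectrum. Hence $\|u_p-\psi_p\|\le R^{-2d}$. Interpolating with $\|u_p-\psi_p\|_{H^d}\le CR^d$ gives the uniform bound.

(G2) By \eqref{slab}, a short difference occurs with probability at most
$$
CR^{d-3}w^2\sum_{0<|m|\le R^{1/2}}|m|^{-1}\le Cn^2R^{(1-d)/2}.
$$
A repeated difference gives $p,p+m,p+m',p+m+m'\in S$ with $m,m'\ne0$. By \eqref{mu} this forces $m\cdot m'=O(R^{-1/2})$, so $m$ and $m'$ are almost orthogonal. Integrating over planes parallel to $m,m'$, the set of $p$ for which $\mu(p+m)$ and $\mu(p+m')$ are within $Cw$ of $\mu(p)$ has measure at most $CR^{d-2}w^2/(|m||m'|)$. For given $m$, the vector $m'$ lies in a slab of bounded width, so $\sum|m'|^{-1}\le CR^{d-2}$. The total probability is at most
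$$
C\,\frac w{R^2}\,R^{d-2}w^2\,R^{d-1}R^{d-2}\le C\,\frac{n^3}R .
$$

(G3) The mean of the sum over $E$ is $O(\log R)$.

(G4) Let $Y$ be the sum over one block of $b(p)$, where now $b$ is any real smooth function homogeneous of degree zero. Then $\E Y=\ell(\bar b+O(R^{-1/2}))$. The diagonal terms contribute $O(\ell)$ to $\E Y^2$.

For the term $(p,p+m)$, integration in $E$ gives $(h-|\mu(p+m)-\mu(p)|)_+$, with $h=\ell/\nu(|p|^2)$, up to an error $O(h/R)$ supported where the difference is at most $2h$. By \eqref{mu}, integration along $m$ gives $h^2(1+O(R^{-1/2}))/(2|m|)$, and confines $p$ to distance $O(R^{-1/2})$ from the plane $|p+m|=|p|$. Thus the main term is
$$
\frac{c_0}{(1-\ep_0)R^2}\sum_{m\ne0}\int_{\ep_0R^2\le|p|^2\le R^2}h^2\,b(p)b(p+m)\,\delta(|p+m|^2-|p|^2)\,dp .
$$
The errors, including those from the ends of the range of $E$, total $O(\ell^2R^{-1/2})$. The sum is a Riemann sum of relative mesh $1/R$, with an integrable singularity $|m|^{-1}$. Replacing $\sum_m$ by $c_0\int dm$ costs $O(\ell^2/R)$ and gives $\ell^2\bar b^2$.

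Hence ${\rm Var}\,Y\le C\ell$, and $|Y-\ell\bar b|>\theta^{0.7}$ has probability $O(\theta^{-0.6})$. Sum over the $O(\theta^{0.3})$ blocks, for the given $b$ and for $b=1$.
\end{proof}

\subsection{The effective matrix}

Fix a pair $(\kappa,E)$ satisfying (G1)--(G4). By (G2), $X=(g_{p-p'})_{p,p'\in S}$ is a GUE matrix with its diagonal removed. We let it act on the span of the $e_p$, $p\in S$. By (G3) and (G4), $\theta\le|S|\prec n$.

\begin{lemma}\label{effective}
There is a real $\varsigma\prec1$, independent of $W$, such that
$$
K_E={\rm diag}(x_p)+\sqrt tX-t\varsigma
$$
satisfies, for $\psi\in C_c^\infty(\R)$ and $1\le\eta\le t$,
$$
\big\|\psi(\nu(E)(H-E)/\eta)-\psi(K_E/\eta)\oplus0\big\|_1=o(1)\qquad\text{w.o.p.}
$$
\end{lemma}

\begin{proof}
We need two facts about $H_0$. First, $\|(H_0-|p|^2)^je_p\|\le C_j\langle p\rangle^j$. So the spectral measure of $e_p$ gives mass at most
\begin{equation}\label{tail}
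C_j(\langle p\rangle/y)^{2j}
\end{equation}
to the set $|\lambda-|p|^2|\ge y$.

The second fact comes from \cite[Theorem 2.18 and Corollary 5.11]{BLM}. For every $\delta>0$ and $A$ one can write $UH_0U^{-1}=\widetilde H+\mathcal K$. Here $U$ is unitary, $U^{\pm1}$ are pseudodifferential of order zero, and $\mathcal K$ has order $-A$. The operator $\widetilde H$ preserves a partition of the frequencies in which the set containing $p$ has diameter $O(\langle p\rangle^\delta)$. The constants do not depend on $\kappa$. We deduce that, if $\int|\hat f(r)|(1+|r|)dr\le R^C$, then for every $\ep>0$
\begin{equation}\label{quasi}
\langle e_p,f(H_0)e_{p'}\rangle=O(R^{-\infty})\quad\text{if }|p|,|p'|\le20R,\ |p-p'|\ge R^\ep .
\end{equation}
Indeed, by symmetry assume $|p'|\ge R^\ep/2$, and take $\delta=\ep/2$. Up to $O(R^{-\infty})$, the operators $U^{\pm1}$ move frequencies by at most $R^{\ep/2}$. For $q$ this close to $p'$, the vector $e^{ir\widetilde H}e_q$ has frequencies within $CR^{\ep/2}$ of $q$. By Duhamel's formula it differs from $e^{ir(\widetilde H+\mathcal K)}e_q$ by $O(|r|R^{-\ep A})$. Integrating against $\hat f$ gives \eqref{quasi}.

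We apply Lemma \ref{schur} to $\nu(E)(H_0-E)$ and $W$. Now $\cS[B]=\sum_{0<|m|\le10R}e_mBe_{-m}$. Parseval's identity gives $\cS[u_pu_p^*]\le\|u_p\|_\infty^2\le C$, and the sum in \eqref{W1} is bounded by (G3).

Split $|G|=G_1+G_2$ by a smooth cutoff in $H_0$, with $G_1$ supported below $4R^2$ and $G_2$ above $2R^2$. Then $\|\cS[G_2]\|\le CR^d\|G_2\|\le C$. By the last statement in (G1), $G_1=f(H_0)$ with $f$ as in \eqref{quasi}. By \eqref{tail}, $G_1$ is negligible outside $|p|\le3R$. So, up to a negligible operator, $\cS[G_1]$ is a band matrix of width $R^\ep$, with entries bounded by $\Tr G_1\prec1$. Its norm is $\prec R^{d\ep}$ for every $\ep$. This proves \eqref{W1}.

In \eqref{W2} we may therefore replace $u_p$ by $e_p$. The off-diagonal entries are negligible by (G2), \eqref{tail} and \eqref{quasi}. The diagonal entry at $p$ is
$$
\sum_{|q|\le5R}G_{qq}-G_{pp}+\sum_{|q|>5R,\ |q-p|\le10R}G_{qq}.
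$$
The first sum does not depend on $p$, and $|G_{pp}|\le1/n$. In the last sum, \eqref{tail} gives
$$
G_{qq}=\frac{1+O(R^{-1/2})}{\nu(E)(|q|^2-E)} .
$$
That sum is within $O(R^{-1/2})$ of the corresponding integral, which depends only on $|p|=\sqrt E+o(1)$. This proves \eqref{W2}.

Finally $\langle u_p,Wu_{p'}\rangle=g_{p-p'}+O_\prec(R^{-1/2})$ by (G1). Replacing the matrix given by Lemma \ref{schur} by $K_E$, and $u_p$ by $e_p$, costs $O_\prec(n^3R^{-1/2})=o(1)$ in trace norm.
\end{proof}

\begin{lemma}\label{stats}
The spectrum of $K_E$ converges in law to ${\rm Sine}_2$. Moreover, let $\eta=\theta^{0.9}$, let $\psi\ge0$ with $\int\psi^2=1$, and put $F=\psi(K_E/\eta)$ and $A={\rm diag}(b(p/|p|))$. Then
$$
\E\Tr F^2=(1+o(1))\eta,\qquad\E\Tr(AFAF)=o(\eta).
$$
\end{lemma}

\begin{proof}
The matrix $X$ is admissible with $N=|S|$, $c=1/300$, $f_p=e_p$ and $\Lambda=0$. Indeed $\cS[B]=\Tr B-{\rm diag}\,B$, and the error in (A2) is at most $\sum_p\prod_i|\hat u_i(p)|\le N^{-c}$.

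Write $K_E=\sqrt t(D+X-E_*)$, with $D={\rm diag}(x_p)/\sqrt t$ and $E_*=\sqrt t\,\varsigma$. Let $\zeta=(x+iy)/\sqrt t$ with $|x|\le\theta^{1.05}$ and $y\asymp t$. Using (G4) in the blocks and (G3) outside them,
$$
\Tr|D-\zeta|^{-2}=(1+o(1))\,\pi t/y,\qquad\Tr|D-\zeta|^{-1}\prec\sqrt t .
$$
So the curve $\omega(\R)$ passes through $y=(1+o(1))\pi t$ for these $x$. Along this arc $\sqrt t(\zeta-\fm(\zeta))=x+O_\prec(t)$, so its image contains $E_*$. Thus $E_*$ is regular, with $\varrho(E_*)=(1+o(1))\sqrt t$. Theorem \ref{univ}(i) gives the first claim, and Corollary \ref{local}(b) gives the second.

Corollary \ref{local}(a) shows that w.o.p.\ $F$ has rank $O(\eta)$ and $F_{pp}\le C\eta(MM^*)_{pp}$. Here $(MM^*)_{pp}\le C/t$, and its sum over the points outside the blocks is $O_\prec(\theta^{-0.1})$. Hence
\begin{equation}\label{diag}
\E\sum_pF_{pp}^2+\E\sum_{p\text{ outside the blocks}}(F^2)_{pp}=o(\eta).
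\end{equation}
In each block, replace all the $x_p$ by the left endpoint $l\ell$. This changes $K_E$ by at most $\ell=o(\eta)$ in norm. The resulting matrix $\widetilde F$ therefore satisfies $\E\|F-\widetilde F\|_2^2=o(\eta)$, and \eqref{diag} holds for it too. Its law is invariant under permutations $\pi$ preserving each block. Therefore
$$
\E\Tr(A\widetilde FA\widetilde F)=\sum_{p,p'}\E|\widetilde F_{pp'}|^2\ \mathop{\rm avg}_\pi A_{\pi p,\pi p}A_{\pi p',\pi p'} .
$$
By (G4), the average is $o(1)$ when $p\ne p'$ both lie in blocks. The other terms are controlled by \eqref{diag}.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}

\emph{Spacings.} The matrix $K_E$ depends only on the $g_m$ with $m\in S_E-S_E$. Fix $\kappa$ and $m\ne0$. If $m\in S_{E'}-S_{E'}$, then $E'$ is within $Cw$ of $\mu(p)$ for some $p$ with $|p|\le2R$ and $|2p\cdot m+|m|^2|\le1$. There are $O(R^{d-1})$ such $p$. So $K_{E'}$ is independent of $K_E$, except for $E'$ in a set of measure $O_\prec(n^3R)=o(R^2)$.

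Lemmas \ref{good}--\ref{stats} and Chebyshev's inequality now show that the average of $\Phi(\nu(E)(H-E))$ over $[\ep_0R^2,R^2]$, with weight $\nu$, tends to $\Phi_2$ in probability with respect to $(\kappa,W)$. By \eqref{small}, Weyl's law holds for $H$ uniformly. Lemma \ref{gaps}, applied to the eigenvalues in $[\ep_0R^2-1,R^2+1]$, gives the limit in (i), in probability, for these eigenvalues.

\emph{Eigenfunctions.} By Fourier expansion it suffices to treat
$$
A=e^{im\cdot x}{\rm Op}(b),\qquad b\text{ real},\quad|b|\le1,\quad\bar b=0\text{ if }m=0 .
$$
Let $F=\psi(\nu(E)(H-E)/\eta)$ and $F_j=\langle u_j,Fu_j\rangle$. In every eigenbasis,
$$
\sum_jF_j^2\big(1-|\langle u_j,Au_j\rangle|^2\big)\ge\Tr F^2-\Tr(A^*FAF).
$$
For the pairs $(\kappa,E)$ of Lemma \ref{good}, the right side has expectation $(1-o(1))\eta$. For $m=0$ this follows from Lemmas \ref{effective} and \ref{stats}. For $m\ne0$ use in addition that no two points of $S$ differ by $m$.

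Integrate against $\nu(E)\,dE/\eta$. Each eigenvalue receives total weight at most $1+o(1)$, and all terms on the left are nonnegative. By Weyl's law, the mean of $|\langle u_j,Au_j\rangle|^2$ over the same eigenvalues tends to zero in probability, uniformly in the basis.

\emph{The category argument.} Choose countable dense families of functions $f\in C_c(\R^k)$, $k\ge1$, and of operators $A$ as above. List the corresponding errors in (i) and (ii) at the cutoff $J$, taking the supremum over eigenbases in (ii). Let
$$
\Delta_J(V,\kappa)=\sum_l2^{-l}\min(1,\text{$l$-th error}),\qquad\Delta_J(V)=\int\Delta_J(V,\kappa)\,d\kappa .
$$
Eigenvalues are continuous in $V$, and the first $J$ eigenfunctions stay in a compact set when $V$ converges uniformly. Hence $\Delta_J(V,\kappa)$ is upper semicontinuous, and by Fatou's lemma so is $\Delta_J(V)$.

Take $J=\lfloor\int_0^{R^2}\nu\rfloor$. The eigenvalues below $\ep_0R^2$ are a fraction $O(\ep_0^{d/2})$ of the first $J$. Since $\ep_0$ is arbitrary, we have shown that $\E\Delta_J(V_0+\sigma W)\to0$. Adding a constant to $V_0$ does not affect this. By \eqref{small} and the density of trigonometric polynomials, the open sets
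$$
\bigcup_{J\ge i}\{V:\Delta_J(V)<2^{-i}\}
$$
are dense in $c^s$. For $V$ in their intersection there are $J_i\ge i$ with $\sum_i\Delta_{J_i}(V)<\infty$. Then $\Delta_{J_i}(V,\kappa)\to0$ for almost every $\kappa$.\qed

\section{The cubic torus}\label{cubic}

Let $R$ be a power of two, $W$ as in \eqref{Wdef}, and $\sigma=C^{-1}(10R)^{-\alpha}$. In law, $V=V_1+\sigma W$, with $V_1$ Gaussian and independent of $W$. W.o.p.,
$$
\|V_1\|_\infty\le\log R,\qquad|\hat V_1(m)|\le|m|^{-\alpha}\log R\quad(0<|m|\le10R).
$$
We fix such a $V_1$ and put $H_1=-\Delta+V_1$ and $c=(2-\alpha)/20$.

For integers $l\in[R^2,4R^2)$ let $\cE_l=\{\xi\in\Z^3:|\xi|^2=l\}$ and $N_l=|\cE_l|$, and let $\Pi_l$ project on these frequencies. Let $P_l$ and $P_l'$ be the spectral projectors of $H_1$ on $[l-\frac12,l+\frac12)$ and on $\{|\lambda-l|\le R^{4c-\alpha/2}\}$.

A quadruple in $\cE_l$ with sum zero is \emph{nontrivial} if no two of its members are opposite. Let $Q_l$ be the number of these, and $\deg(\xi)$ the number whose first member is $\xi$.

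\subsection{The clusters}

\begin{lemma}\label{clusters}
After discarding values of $l$ with $\sum N_l=o(R^3)$, we have $N_l\ge R/\log R$, $Q_l\prec N_l$, and
\begin{equation}\label{traces}
(N_l-\Tr P_l'\Pi_l)+(\Tr P_l-\Tr P_l'\Pi_l)\le R^{1-2c}.
\end{equation}
\end{lemma}

\begin{proof}
For $\xi\in\cE_l$ write $k_m=|\xi+m|^2-l$, and set
$$
q(\xi)^2=\sum_{m\ne0}\frac{|\hat V_1(m)|^2}{1+k_m^2},\qquad\psi_\xi=e_\xi-\sum_{k_m\ne0}\frac{\hat V_1(m)}{k_m}e_{\xi+m}.
$$
Then $\|\psi_\xi-e_\xi\|\le2q(\xi)$ and $(H_1-l)\psi_\xi=\Pi_lV_1e_\xi+V_1(\psi_\xi-e_\xi)$. Consequently
$$
\|(1-P_l')e_\xi\|\prec R^{\alpha/2-4c}q(\xi).
$$

We average $q$ over $R\le|\xi|<2R$. The modes $|m|>10R$ contribute $O_\prec(R^{-2})$. For a dyadic range $|m|\asymp L\le10R$, Lemma \ref{arith}(b) shows that the average of $\sum_m(1+|k_m|)^{-1}$ is $O_\prec(L^2/R)$. We may bound the $\ell^2$ norm by the $\ell^1$ norm, or use Cauchy--Schwarz in $\xi$. So this range contributes
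$$
\prec\min\big(L^{2-\alpha}R^{-1},\,L^{1-\alpha}R^{-1/2}\big)\le R^{-\alpha/2}.
$$
It follows that $\sum_l(N_l-\Tr P_l'\Pi_l)\prec R^{3-4c}$. Since $\|V_1\|_\infty\prec1$, the min-max principle gives $\sum_l\Tr P_l=\sum_lN_l+O_\prec(R)$.

Both brackets in \eqref{traces} are nonnegative, so \eqref{traces} fails for at most $R^{2-c}$ values of $l$. Since $N_l\prec R$, these can be discarded. So can those with $N_l<R/\log R$. The bound on $Q_l$ follows from Lemma \ref{arith}(c) and Markov's inequality.
\end{proof}

Fix one of the remaining $l$ and drop it from the notation. Let $N=\Tr P=(1+o(1))N_l$. On the range of $P$, with a real basis, put
$$
D=\sigma^{-1}(H_1-l),\qquad X=PWP .
$$
By \eqref{traces}, all but $o(N)$ eigenvalues of $D$ are $O(R^{\alpha/2+4c})=O(R^{1-6c})$. So $D$ satisfies the hypothesis of Theorem \ref{univ}(ii).

\begin{lemma}
The matrix $X$ is admissible, with $\beta=1$.
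\end{lemma}

\begin{proof}
Let $L=1+|-\Delta-l|$. Then $\|LP\|\prec1$. For a finite rank operator $A$, let $k_A(x)$ be the diagonal of its kernel, so that $\hat k_A(m)=\sum_\xi A_{\xi+m,\xi}$. By Lemma \ref{arith}(a),
$$
\sum_\xi L(\xi)^{-3/2}L(\xi+m)^{-3/2}\prec1
$$
uniformly in $m\ne0$. Cauchy--Schwarz gives
\begin{equation}\label{L4}
\|k_A-\Tr A\|_{L^2}\prec\|L^{3/4}AL^{3/4}\|_2,\qquad\|u\|_{L^4}\prec\|Lu\|^{3/4}\|u\|^{1/4};
\end{equation}
the second bound follows from the first with $A=uu^*$.

Let $u_i$ be unit vectors in the range of $P$. Their parts with frequency above $5R$ have $L^2$ norm $\prec R^{-2}$, hence $L^4$ norm $\prec R^{-1/2}$. So the part of $\bar u_iu_j$ with frequency above $10R$ has $L^2$ norm $\prec R^{-1/2}$. By Parseval's identity,
\begin{equation}\label{cov}
\E\langle u_1,Xu_2\rangle\langle u_3,Xu_4\rangle=\int\bar u_1u_2\bar u_3u_4-\langle u_1,u_2\rangle\langle u_3,u_4\rangle+O_\prec(R^{-1}).
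\end{equation}
Use the singular value decompositions of $A$ and $B$. The two expectations in (A1) become
$$
\int k_Ak_B-\Tr A\Tr B\qquad\text{and}\qquad\int k_Ak_B-\Tr AB,
$$
with errors $\prec R^{-1}\|A\|_1\|B\|_1\prec\|A\|_2\|B\|_2$. Now (A1) follows from \eqref{L4}.

For (A2) take $f_\xi=Pe_\xi$, $\xi\in\cE$, and
$$
\Lambda=P\Big(N^c(1-\Pi)+\sum_{\xi\in\cE}\deg(\xi)e_\xi e_\xi^*\Big)P .
$$
By Lemma \ref{clusters}, $\Tr\Lambda\prec N$. Let the $u_i$ be real and satisfy \eqref{deloc}. Then $\|(1-\Pi)u_i\|\le N^{-c/4}$, and \eqref{L4} gives
$$
\int u_1u_2u_3u_4=\sum_{\xi_i\in\cE,\ \sum\xi_i=0}\ \prod_i\hat u_i(\xi_i)+O_\prec(N^{-c/16}).
$$
The nontrivial quadruples contribute at most
$$
N^{-c}\max_i\sum_\xi\deg(\xi)|\hat u_i(\xi)|^2\le N^{-c/2}.
$$
The others give the sum of the three pairings $\langle u_i,u_j\rangle\langle u_{i'},u_{j'}\rangle$, up to $O(N^{-c/2})$; quadruples belonging to two pairings contribute only $O(N^{-c})$. One pairing cancels in \eqref{cov}, and the remaining two are the GOE covariance.
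\end{proof}

\subsection{Proof of Theorem \ref{main2}}

Theorem \ref{univ}(ii) applies to $PHP=l+\sigma(D+X)$. We compare this matrix with $H$.

The operator $\E WL^{-1}W$ is the Fourier multiplier $\sum_{0<|m|\le10R}L(\xi+m)^{-1}$, which is $O_\prec(R)$ by Lemma \ref{arith}(a). After a truncation at polynomially large frequencies, \eqref{NCK} gives
$$
\|L^{-1/2}WL^{-1/2}\|\prec R^{1/2}.
$$
Also $\|\sigma W\|_\infty\prec R^{3/2-\alpha}$, which tends to zero.

Let $Q=1-P$ and $|\lambda-l|\le1/4$. W.o.p., the inverse $K$ of $Q(H-\lambda)Q$ on the range of $Q$ has norm at most $5$. The number $j_0$ of its negative eigenvalues equals the number of eigenvalues of $H_1$ below $l-1/2$. From $(H-\lambda)K=Q+\sigma PWK$ we get $\|LK\|\prec1$, and by interpolation $\|L^{1/2}KL^{1/2}\|\prec1$. The Schur complement of $H-\lambda$ is $PHP-\lambda-\sigma^2PWKWP$, and
$$
\sigma^2\|PWKWP\|\prec\sigma^2R\prec\sigma N^{-1/2}R^{3/2-\alpha}.
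$$
Inertia is additive under Schur complements. Hence, w.o.p.,
$$
\lambda_{j_0+j}(H)=\lambda_j(PHP)+o(\sigma N^{-1/2})
$$
whenever $|\lambda_j(PHP)-l|\le1/5$. This covers all but $o(N)$ indices. Since $\varrho_j\le\sqrt N$, the conclusion of Theorem \ref{univ}(ii) holds for these consecutive eigenvalues of $H/\sigma$.

The measure ${\sf P}_1$ is carried by $(0,\infty)^k$, where $f$ is continuous, and homogeneity removes the factors $\varrho_j/\sigma$. So, w.o.p., the mean of $f(\gap_j)$ over each retained cluster is $\int f\,d{\sf P}_1+o(1)$.

Let $J_R=\#\{\xi:|\xi|<R\}$. The retained clusters have $O_\prec(R)$ elements each, and cover all but $o(R^3)$ of the indices between $J_R$ and $J_{2R}$. Therefore
$$
\max_{J_R<J\le J_{2R}}\Big|\sum_{J_R<j\le J}\Big(f(\gap_j)-\int f\,d{\sf P}_1\Big)\Big|=o(R^3)\qquad\text{w.o.p.}
$$
This statement involves only $V$. The Borel--Cantelli lemma and summation over dyadic $R$ finish the proof.\qed

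\appendix

\section{Lattice points on spheres}

Part (a) below is classical; see for instance \cite{BR}. Nontrivial quadruples on a single sphere were estimated in \cite{BM}. We need a nearly optimal bound, but only on average.

\begin{lemma}\label{arith}
The following hold in $\Z^3$.
\begin{itemize}
\item[(a)] For $m\ne0$, $\#\{\xi\in\cE_l:\xi+m\in\cE_{l'}\}\le C_\ep(1+l+l')^\ep$. Also $N_l\le C_\ep(1+l)^{1/2+\ep}$.
\item[(b)] For $L\le20R$ and $k\in\Z$, there are $O(R^2L^2)$ pairs with $|\xi|\le2R$, $0<|m|\le L$ and $|\xi+m|^2-|\xi|^2=k$.
\item[(c)] $\sum_{l\le4R^2}Q_l\prec R^3$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The product $\xi\cdot m$ is prescribed. So $\xi$ is determined by $\xi\times m$, a vector of prescribed squared length $h$ in $m^\perp\cap\Z^3$. In a reduced basis the norm on this lattice is $ax^2+2bxy+a'y^2$, with $a\le|m|^2$, and
$$
ah=(ax+by)^2+(aa'-b^2)y^2 .
$$
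For $h>0$, the number of integers of norm $ah$ in an imaginary quadratic field is at most six times the number of divisors of $ah$. The bound on $N_l$ follows by summing over $l'$ with $m=(0,0,1)$.

(b) For fixed $m$, the points $\xi$ lie in an affine plane lattice of covolume $|m|/\gcd(m)$. Their number is $O(R^2\gcd(m)/|m|+R)$. Sum over $m$.

(c) For a nontrivial quadruple, the vectors $\xi_1+\xi_2$, $\xi_1+\xi_3$, $\xi_1+\xi_4$ are nonzero and mutually orthogonal, and their sum is $2\xi_1$. So it suffices to count orthogonal triples of nonzero vectors of length at most $4R$. They are multiples of triples $(u,v,w)$ of primitive vectors.

Write $v\times w=\pm xu$, $w\times u=\pm yv$, $u\times v=\pm zw$, with positive integers $x,y,z$. Comparing determinants gives
$$
|u|^2=yz,\qquad|v|^2=xz,\qquad|w|^2=xy .
$$
Each primitive triple has $O(R^3/(xyz))$ admissible multiples. Given $x,y,z$, it is determined, up to the $48$ symmetries of the cube, by the position of $\Z^3$ relative to the basis $u,v,w$. We count these positions. Let $h=\gcd(x,y,z)$.

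The lattice $\mathcal L=w^\perp\cap\Z^3$ contains $\Z u+\Z v$ with index $z$. Since $u,v$ are primitive, $\mathcal L=\Z u+\Z(v+ju)/z$ with $j$ a unit modulo $z$. Integrality of the norm gives $x+j^2y\equiv0\pmod z$. This leaves $O_\prec(h)$ choices of $j$.

Next, $\Z^3=\mathcal L+\Z(e+w/|w|^2)$ with $e$ in the dual lattice $\mathcal L'$. Since $w$ is primitive, $e$ generates $\mathcal L'/\mathcal L$, a group of order $xy$. Moreover $|e|^2+1/(xy)\in\Z$. Any other possible class is $j'e$ with $j'^2\equiv1\pmod{xy}$, so there are $O_\prec(1)$ choices.

The total is $\prec R^3\sum_{xyz\le64R^3}h/(xyz)\le CR^3\log^3R$.
\end{proof}

\section{From energy averages to spacings}

\begin{lemma}\label{gaps}
Let $\lambda_1\le\dots\le\lambda_N$, and let $\varrho>0$ on a set $\cR\subset\R$ with $\int_\cR\varrho=(1+o(1))N$. Assume that $\varrho(E')/\varrho(E)\to1$ whenever $E,E'\in\cR$ and $E-E'=O(1/\varrho(E))$. Assume also that $\{\varrho(E)(\lambda_j-E)\}_j$ converges in law to ${\rm Sine}_\beta$ when $E$ has density proportional to $\varrho$ on $\cR$.

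Put $\varrho_j=\varrho(E)$ for any $E\in\cR$ with $\varrho(E)|\lambda_j-E|\le1$, and $\varrho_j=1$ if there is none. Then the empirical law of $\varrho_j\gap_j$ tends to ${\sf P}_\beta$.
\end{lemma}

\begin{proof}
Take $0\le f\in C_c((0,\infty)^k)$ and $0\le\chi\in C_c(-1,1)$ with $\int\chi=1$. The functional
$$
F(\{x_j\})=\sum_j\chi(x_j)f(x_{j+1}-x_j,\dots,x_{j+k}-x_{j+k-1})
$$
is continuous at simple configurations, and its ${\rm Sine}_\beta$ expectation is $\int f\,d{\sf P}_\beta$. By slow variation,
$$
\int_\cR\chi\big(\varrho(E)(\lambda_j-E)\big)\varrho(E)\,dE\le1+o(1),
$$
and $\varrho(E)=(1+o(1))\varrho_j$ where the integrand is nonzero. Fatou's lemma gives
$$
\liminf\frac1N\sum_jf(\varrho_j\gap_j)\ge\int f\,d{\sf P}_\beta .
$$
The empirical measures have mass at most one and ${\sf P}_\beta$ is a probability measure, so this implies weak convergence.
\end{proof}

Countably many functionals $\Phi$ determine convergence in law. Hence a given accuracy in the conclusion follows from sufficient accuracy for finitely many $\Phi$. So the lemma also applies to random sequences, in probability or w.o.p.

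\end{document}
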